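\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}

\begin{document}

\title{An h-principle for log symplectic structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov's existence theorem for symplectic forms fails on closed manifolds. It still fails when the form is allowed a logarithmic pole along a smooth hypersurface. We show that it holds when poles along hypersurfaces with normal crossings are allowed: every stable complex structure on a closed $2n$-manifold is induced by a log symplectic form with poles along $2n+1$ hypersurfaces. In particular, all closed orientable $4$-manifolds and all closed almost complex manifolds carry Poisson structures of this type. An odd-dimensional version and a consequence for regular Poisson structures are also given.
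\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Our starting point is a theorem of Gromov \cite{Gr}.

\begin{thm}\label{gromov}
On an open manifold, every nondegenerate $2$-form is homotopic to a symplectic form.
\end{thm}

With the aim of producing Poisson structures from homotopical data, Bertelson \cite{Be} extended this theorem to open foliated manifolds. Neither result applies to a closed manifold. There, a symplectic form has a cohomology class with nonzero top power, and in dimension four it is also subject to the constraints found by Taubes \cite{Ta}.

On a closed manifold one can instead look for a Poisson structure that is symplectic almost everywhere and degenerates mildly. The best studied structures of this kind are the inverses of symplectic forms with a logarithmic pole along a smooth hypersurface \cite{GMP}. They are again obstructed. On a closed $2n$-manifold there must be a degree two class $a$ with $a^{n-1}\neq0$ (M\u{a}rcu\c{t} and Osorno Torres \cite{MO}). Cavalcanti \cite{Ca} found a second condition, which excludes for instance $\mathbb{CP}^2\#\mathbb{CP}^2$. We consider the next class, in which the polar hypersurfaces may cross \cite{GLPR,MS}.

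\begin{dfn}\label{def}
A \emph{divisor} on a manifold $X$ is a finite family of smooth functions $f_i$ such that, at each point, the differentials of those $f_i$ that vanish there are linearly independent. Its \emph{log tangent bundle} is the vector bundle $A$ whose sections are the vector fields tangent to all the hypersurfaces $Z_i=f_i^{-1}(0)$. A \emph{log symplectic structure} is a divisor together with a closed nondegenerate section $\omega$ of $\Lambda^2A^*$.
\end{dfn}

The inverse of $\omega$ is a smooth Poisson structure on $X$. Its top exterior power is $\prod f_i$ times a nowhere vanishing multivector field. The bundle $A$ is stably isomorphic to $TX$, so a log symplectic structure induces a \emph{stable complex structure}, that is, a complex structure on the sum of $TX$ and a trivial bundle. Our main result says that there is no other obstruction.

\begin{thm}\label{main}
A closed manifold of dimension $2n\geq2$ admits a log symplectic structure if and only if it admits a stable complex structure. Moreover, every stable complex structure is induced, up to homotopy, by a log symplectic structure whose divisor has $2n+1$ members.
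\end{thm}

\begin{cor}\label{examples}
The following closed manifolds are log symplectic: all orientable $4$-manifolds, all spin$^c$ $6$-manifolds, all homotopy spheres of even dimension, and all manifolds that carry a nondegenerate $2$-form.
\end{cor}

Definition~\ref{def} requires each hypersurface to have a global equation. This is automatic when $H^1(X;\Z/2)=0$. It strengthens the existence statement, and it is used in the converse. Crossings of high order cannot be avoided: if $H^2(X;\R)=0$, then some point lies on at least $n$ of the hypersurfaces (Proposition~\ref{depth}).

The closest earlier results that we know of are the following. For a smooth polar hypersurface, Frejlich, Mart\'\i nez Torres and Miranda \cite{FMM} proved an existence h-principle on open manifolds. Cavalcanti \cite{Ca} showed, by means of achiral Lefschetz fibrations, that a closed simply connected $4$-manifold becomes log symplectic after connected sum with $S^2\times S^2$. For normal crossings there are toric examples \cite{GLPR} and an example on $S^4$ \cite{MS}. The hypothesis of Theorem~\ref{main} is also the one under which Cannas da Silva \cite{CdS} constructed folded symplectic forms. Such a form does not define a Poisson structure, and trading its fold for a smooth logarithmic pole requires the fold to fiber over the circle.

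The proof uses two known theorems about Weinstein domains to reduce the problem to a single model on the sphere $S^{2n}$. The model must be log symplectic and must restrict to a log symplectic structure on each member of a complete flag of great spheres $S^{2n}\supset S^{2n-2}\supset\dots\supset S^0$. The reduction and the model are the new ingredients.

Section~\ref{background} collects the definitions and the results that we quote, and Section~\ref{outline} sketches the argument. The model is constructed in Section~\ref{flag} and the reduction is carried out in Section~\ref{spin}. Section~\ref{proof} completes the proof of Theorem~\ref{main}. Section~\ref{complements} contains the examples, the bound on crossings and an odd-dimensional version. Section~\ref{regular} returns to regular Poisson structures.

\section{Log symplectic structures and Weinstein domains}\label{background}

\subsection{The log tangent bundle}

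Let $(f_1,\dots,f_r)$ be a divisor on $X$. Near any point, the $f_i$ that vanish there can be taken as the first coordinates $x_1,\dots,x_d$ of a chart. Then $A$ has the local frame $x_1\del_1,\dots,x_d\del_d,\del_{d+1},\del_{d+2},\dots$. Sections of $A$ are called \emph{log vector fields} and sections of $\Lambda^*A^*$ are called \emph{log forms}. Log forms are generated by smooth forms and the $df_i/f_i$. The exterior derivative and Cartan's formula extend to them by continuity. We do not distinguish two divisors whose members differ by positive factors.

There is an exact sequence of vector bundles
\begin{equation}\label{sequence}
0\longrightarrow A\longrightarrow TX\oplus\R^r\longrightarrow\R^r\longrightarrow0 .
\end{equation}
The first map is $V\mapsto\big(V,(Vf_i/f_i)_i\big)$ and the second is $(v,a)\mapsto(df_i(v)-a_if_i)_i$. Exactness is immediate in the coordinates above. Hence $A\oplus\R^r\simeq TX\oplus\R^r$, canonically up to a contractible choice. This defines the stable complex structure \emph{induced} by a log symplectic form. Replacing $f_1$ by $-f_1$ composes the isomorphism with a reflection of $\R^r$, and so replaces the induced structure by the opposite one.

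\subsection{Transversals}

Let $\omega$ be a log symplectic form on $X$. Our sign convention for the Poisson bracket is that $\{u,v\}=1$ for the form $du\wedge dv$. The closed disc of radius $\eps$ in the $(u,v)$-plane is denoted by $D_\eps$.

\begin{dfn}
A compact submanifold $C\subset X$ without boundary is a \emph{transversal} if the divisor restricts to a divisor on $C$ and $\omega$ restricts to a log symplectic form $\omega_C$ on $C$.
\end{dfn}

The normal bundle of a transversal is identified with the $\omega$-orthogonal of its log tangent bundle $A_C$ in $A|_C$. In particular it is oriented.

\begin{lem}\label{criterion}
Suppose that $X$ is closed and that $C$ is the common zero set of functions $h_1,\dots,h_{2k}$ whose matrix of brackets $(\{h_a,h_b\})$ is invertible along $C$. Then $C$ is a transversal.
\end{lem}

\begin{proof}
The differentials $dh_a$ are independent along $C$, and the Hamiltonian vector fields of the $h_a$ span a complement to $TC$. These are log vector fields. So $C$ is transverse to every intersection of the $Z_i$, and the divisor restricts to a divisor. The same fields span a symplectic subbundle of $A|_C$. Its orthogonal is the common kernel of the $dh_a$, which is $A_C$. Thus $A_C$ is symplectic.
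\end{proof}

The symplectic neighborhood theorem holds in this setting, with the usual proof.

\begin{lem}\label{tube}
Let $C$ be a transversal of codimension two, with a positive trivialization of its normal bundle. Then $C$ has a tubular neighborhood $D_\eps\times C$, inducing this trivialization up to homotopy, in which the divisor is pulled back from $C$ and
$$\omega=du\wedge dv+\omega_C .$$
\end{lem}

\begin{proof}
Choose log vector fields $V_1,V_2$ whose values along $C$ form a symplectic frame of the orthogonal of $A_C$, in the given homotopy class. Send $(u,v,y)$ to the image of $y\in C$ under the time-one flow of $uV_1+vV_2$. For small $(u,v)$ this is a tubular neighborhood. The flows preserve each $Z_i$ and the sign of each $f_i$, so the divisor is pulled back from $C$.

The log forms $\omega$ and $\omega_0=du\wedge dv+\omega_C$ agree at the points of $C$. The radial homotopy in $(u,v)$ gives a log $1$-form $\beta$, vanishing to second order along $C$, with $\omega-\omega_0=d\beta$. Near $C$, the equation $\iota_{V_t}(\omega_0+t\,d\beta)=-\beta$ defines log vector fields $V_t$ that vanish to second order along $C$. Their flow preserves the divisor, and at time one it pulls $\omega$ back to $\omega_0$.
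\end{proof}

\subsection{Weinstein domains}

We refer to \cite{CE} for Weinstein domains. They are not assumed to be connected, and in dimension zero they are finite sets. We write $\omega_F$ for the symplectic form of a Weinstein domain $F$, and $J_F$ for a compatible almost complex structure. The backward Liouville flow embeds $(F,c\,\omega_F)$ symplectically in $(F,\omega_F)$ for every $0<c\leq1$.

The double $\del(F\times[-1,1])$ of $F$ inherits a stable complex structure from $J_F$. More generally, let $X_+$ and $X_-$ be Weinstein domains with the same contact boundary $\Gamma$. The manifold $X_+\cup_\Gamma X_-$ is obtained from the double of $X_+$ by replacing $X_+\times\{-1\}$ with $X_-$. The almost complex structures of $X_+$ and $X_-$ agree near $\Gamma$. So this manifold also has a stable complex structure, which we call \emph{folded}.

\begin{thm}[\cite{HH,EP,Br}]\label{fold}
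Every closed manifold $X^{2n}$ with a stable complex structure can be written as $X_+\cup_\Gamma X_-$, for Weinstein domains $X_\pm$ with the same contact boundary, in such a way that the folded structure is homotopic to the given one.
\end{thm}

In dimension four such decompositions are due to Baykur \cite{Ba}. The general case is derived as follows (cf.\ Breen \cite{Br}). The stable complex structure is represented by an almost contact structure on $X\times\R$, hence by a contact structure \cite{Gr}. By the theorem of Honda and Huang \cite{HH} (see also Eliashberg and Pancholi \cite{EP}), the hypersurface $X\times\{0\}$ is isotopic to a convex hypersurface whose two halves $X_\pm$ are Weinstein. Over each half, the contact hyperplanes project conformally symplectically onto $TX_\pm$. Near the dividing set $\Gamma$, the contact germ is determined by the contact structure of $\Gamma$. It is therefore the same as for the double of $X_+$ inside the contactization $X_+\times\R$.

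The second result is the existence of Lefschetz fibrations, due to Giroux and Pardon. We state it in the form that we use.

\begin{thm}[\cite{GP}]\label{lefschetz}
Let $F'$ be a Weinstein domain of dimension $2k+2\geq2$. There exist a Weinstein domain $F$ of dimension $2k$, a symplectomorphism $\phi$ of $F$ equal to the identity near $\del F$, a compact symplectic manifold with corners $(E,\Omega)$, and a smooth map $p:E\to D_R$ with the following properties.
\begin{enumerate}
\item[a)] The boundary of $E$ is the union of the faces $T_\phi=p^{-1}(\del D_R)$ and $\del F\times D_R$. Near the second face, $(E,\Omega,p)$ is the product $F\times D_R$ with the form $\omega_F+du\wedge dv$.
\item[b)] Over a collar of $\del D_R$, the map $p$ is the flat bundle with fiber $F$ and monodromy $\phi$. In its flat local trivializations, which extend the one in a), we have $\Omega=\omega_F+du\wedge dv$.
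\item[c)] For some $c'>0$, there is a symplectic embedding of $(F',c'\omega_{F'})$ in the interior of $E$ that is isotopic to a diffeomorphism onto $E$ with its corners rounded.
\end{enumerate}
\end{thm}

Indeed, by \cite[Theorem 1.10]{GP}, the domain $F'$ is deformation equivalent to the total space of a Lefschetz fibration with Weinstein fiber $F$. Take for $E$ the standard exact model of that fibration \cite[\S16]{Se}, flattened over a collar of the boundary, over a disc of large area. Then $\phi$ is a product of Dehn twists, and a) and b) hold. Deformation equivalent Liouville domains have symplectomorphic completions, by a map isotopic to the given identification \cite[Proposition 11.8]{CE}. The backward Liouville flow then gives c). For $k=0$, the map $p$ is simply a branched covering of the disc.

\section{Outline of the proof}\label{outline}

By Theorem~\ref{fold}, it is enough to treat the double of a Weinstein domain $F_n$ of dimension $2n$, provided that the log symplectic form is a multiple of $\omega_{F_n}$ on the two copies of $F_n$. One of the copies can then be exchanged for any other filling of its boundary.

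Theorem~\ref{lefschetz} produces Weinstein domains $F_n,F_{n-1},\dots,F_0$, each the fiber of a Lefschetz fibration on the preceding one. Let $B_k$ be a ball of dimension $2n-2k+1$ with boundary $C_k$, and consider the closed $2n$-manifolds
$$X_k=\del(F_k\times B_k)=(F_k\times C_k)\cup(\del F_k\times B_k).$$
The first, $X_0$, is a union of spheres. The last, $X_n$, is the double of $F_n$. One passes from $X_k$ to $X_{k+1}$ by replacing the trivial bundle $F_k\times C_k\to C_k$ with a singular fibration. On each disc normal to the great sphere $C_{k+1}\subset C_k$, the new fibration is the Lefschetz fibration of $F_{k+1}$. Away from these discs it is flat. We call this operation \emph{spinning}.

Spinning is compatible with a log symplectic form that is a product on $F_k\times C_k$, as long as $C_{k+1}$ is a transversal in $C_k$, cooriented as the boundary of a hemisphere. So we need a log symplectic sphere in which all the $C_k$ are transversals. These spheres are null-homologous, which is impossible for symplectic submanifolds of a closed symplectic manifold. This is the step at which the poles are needed.

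\section{A flag on the sphere}\label{flag}

Let $m=2n$, and regard $S^m$ as the quotient of $\R^{m+1}-\{0\}$ by positive dilations. The coordinates $x_0,\dots,x_m$, divided by $|x|$, form a divisor on $S^m$. The vector fields $e_i=x_i\,\del/\del x_i$ descend to commuting log vector fields. They span $A$, with the single relation $\sum e_i=0$. For instance, in the coordinates $y_i=x_i/x_0$ we have $e_i=y_i\,\del/\del y_i$ for $i\geq1$.

Fix distinct real numbers $b_0,\dots,b_m$ and set
\begin{equation}\label{pi}
\pi=\sum_{i<j}\frac{e_i\wedge e_j}{b_i-b_j}\,.
\end{equation}
This is a Poisson structure, because the $e_i$ commute. Brackets with these coefficients are familiar from the theory of the Toda lattice (see \cite{FG}). For a polynomial $P\in\R[t]$ put
$$\ell_P(x)=\sum_{i=0}^mP(b_i)\,x_i ,$$
and write $\ell_a$ for $\ell_{t^a}$. For $0\leq k\leq n$ define
$$C_k=\{\ell_0=\dots=\ell_{2k-1}=0\}\subset S^m .$$
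Vandermonde matrices are invertible. Hence $C_k$ is a great sphere of dimension $m-2k$, and each of its points has at least $2k+1$ nonzero coordinates.

\begin{lem}\label{bracket}
Let $P$ and $Q$ have degree less than $2k$. At a unit vector $x\in C_k$,
\begin{equation}\label{wronskian}
\Big\{\frac{\ell_P}{|x|},\frac{\ell_Q}{|x|}\Big\}=\frac12\sum_{i=0}^m(PQ'-P'Q)(b_i)\,x_i^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\ell_P$ and $\ell_Q$ vanish at $x$, the left-hand side equals the bracket of $\ell_P$ and $\ell_Q$ for the bivector (\ref{pi}) on $\R^{m+1}$. This bracket is
$$\sum_{i\neq j}\frac{P(b_i)Q(b_j)}{b_i-b_j}\,x_ix_j=\frac12\sum_{i\neq j}K(b_i,b_j)\,x_ix_j,
\qquad K(s,t)=\frac{P(s)Q(t)-P(t)Q(s)}{s-t}\,.$$
Now $K=\sum K_{ab}\,s^at^b$ is a polynomial of degree less than $2k$ in each variable. Therefore the sum over \emph{all} pairs $(i,j)$ vanishes on $C_k$:
$$\sum_{i,j}K(b_i,b_j)\,x_ix_j=\sum_{a,b}K_{ab}\,\ell_a(x)\,\ell_b(x)=0 .$$
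So the bracket equals $-\frac12\sum_iK(b_i,b_i)\,x_i^2$. Finally, $K(t,t)=(P'Q-PQ')(t)$.
\end{proof}

\begin{lem}\label{pfaffian}
For $1\leq k\leq n$, the matrix of brackets of $\ell_0/|x|,\dots,\ell_{2k-1}/|x|$ has positive Pfaffian at every point of $C_k$.
\end{lem}

\begin{proof}
The computation is a case of de Bruijn's formula \cite{dB}. On the space of polynomials of degree less than $2k$, consider the linear forms $\delta_i(P)=P(b_i)$ and $\delta_i'(P)=P'(b_i)$. The skew form (\ref{wronskian}) is $\frac12\sum x_i^2\,\delta_i\wedge\delta_i'$. Its $k$-th exterior power, divided by $k!$, is
$$2^{-k}\sum_{|I|=k}\ \Big(\prod_{i\in I}x_i^2\Big)\bigwedge_{i\in I}\delta_i\wedge\delta_i' .$$
The value of $\bigwedge_{i\in I}\delta_i\wedge\delta'_i$ on the basis $1,t,\dots,t^{2k-1}$ is a confluent Vandermonde determinant. The Pfaffian is therefore
$$2^{-k}\sum_{|I|=k}\ \prod_{i\in I}x_i^2\prod_{\substack{i,j\in I\\ i<j}}(b_i-b_j)^4 .$$
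No term is negative. Some term is positive, because $x$ has at least $k$ nonzero coordinates.
\end{proof}

\begin{prop}\label{model}
The bivector $\pi$ is the inverse of a log symplectic form $\sigma$ on $S^{2n}$, with the following properties.
\begin{enumerate}
\item[i)] Each $C_k$ is a transversal.
\item[ii)] The symplectic orientation of the normal bundle of $C_{k+1}$ in $C_k$ is the one given by $(\ell_{2k},\ell_{2k+1})$.
\item[iii)] The induced stable complex structure extends over the unit ball of $\R^{2n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The section $\pi$ of $\Lambda^2A$ has constant coefficients, so it has constant rank. By Lemma~\ref{pfaffian} with $k=n$, that rank is $2n$. The inverse $\sigma$ has constant coefficients in a commuting frame, so it is closed. Lemmas~\ref{criterion} and~\ref{pfaffian} give i).

At a point of $C_{k+1}$, the covectors $d\ell_0,\dots,d\ell_{2k+1}$ span a space on which $\pi$ is symplectic. By Lemma~\ref{pfaffian} they form a positive basis of it, and the first $2k$ of them form a positive basis of a symplectic subspace. So the last two form a positive basis of the quotient. The quotient is the conormal space of $C_{k+1}$ in $C_k$, with its symplectic structure. This gives ii).

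The coordinates $x_i$ also form a divisor on $\R^{2n+1}$. Its log tangent bundle has the global frame $e_0,\dots,e_{2n}$, and (\ref{sequence}) identifies it stably with the tangent bundle over the whole ball. Along the sphere, both bundles split off the Euler field $\sum e_i$, and the identification reduces to the one for the sphere. A complex structure compatible with $\sigma$ can be chosen constant in the frame $(e_i)$. It then extends over the ball, which gives iii).
\end{proof}

\section{Spinning}\label{spin}

Let $\sigma_k$ be the restriction of $\sigma$ to $C_k$. Let $B_k$ be the unit ball of the linear subspace spanned by $C_k$. Corners are rounded without further mention.

\begin{prop}\label{spinning}
Let $F$ be a Weinstein domain of dimension $2k\leq2n$. For every sufficiently small $c>0$, the manifold $\del(F\times B_k)$ has a log symplectic structure, with a divisor of $2n+1$ members, that satisfies the following conditions.
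\begin{enumerate}
\item[(1)] On $F\times C_k$, the divisor is pulled back from $C_k$ and the form is $c\,\omega_F+\sigma_k$.
\item[(2)] The induced stable complex structure is homotopic, relative to $F\times C_k$, to the restriction of $J_F\times J$ for some stable complex structure $J$ on $B_k$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to obtain one value of $c$. Indeed, the backward Liouville flow on $F\times C_k$ extends to an isotopy of $\del(F\times B_k)$, and pulling back by this isotopy gives all smaller values.

We argue by induction on $k$. For $k=0$ the manifold is a union of spheres, and we put the form $\sigma$ on each of them. Condition (2) is Proposition~\ref{model}~iii).

Let now $F'$ have dimension $2k+2\leq2n$, and take $F,\phi,E,\Omega,p,R$ from Theorem~\ref{lefschetz}. We abbreviate $C=C_k$, $B=B_k$, $C'=C_{k+1}$ and $B'=B_{k+1}$.

\medskip
\noindent{\bf First step: the base.}
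By Proposition~\ref{model} and Lemma~\ref{tube}, the sphere $C'$ has a tubular neighborhood $D_\eps\times C'$ in $C$, on which the divisor is pulled back from $C'$ and
\begin{equation}\label{product}
\sigma_k=du\wedge dv+\sigma_{k+1}.
\end{equation}
By Proposition~\ref{model}~ii), we can choose it to induce the linear framing $(\ell_{2k},\ell_{2k+1})$. It is then ambiently isotopic to the standard tubular neighborhood. So we may identify $B$ with $D_\eps\times B'$ in such a way that
$$C=(D_\eps\times C')\cup(\del D_\eps\times B'),$$
where the first piece is our tubular neighborhood. All this remains true when $\eps$ is decreased.

Choose $c$ so small that the induction hypothesis applies to $F$ and that we may take $\eps=\sqrt c\,R$. Replace $p$ by $\sqrt c\,p$. Then $p$ maps $E$ to $D_\eps$, and in the trivializations a) and b) we have
\begin{equation}\label{scaled}
c\,\Omega=c\,\omega_F+du\wedge dv .
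\end{equation}

\noindent{\bf Second step: the manifold.}
The manifold $X=\del(F\times B)$ has a log symplectic structure by induction. It is the union of three pieces,
$$X=(F\times D_\eps\times C')\ \cup\ (F\times\del D_\eps\times B')\ \cup\ (\del F\times D_\eps\times B').$$
Since $\del E=T_\phi\cup(\del F\times D_\eps)$, the manifold $X'=\del(E\times B')$ has a similar decomposition,
$$X'=(E\times C')\ \cup\ (T_\phi\times B')\ \cup\ (\del F\times D_\eps\times B').$$
The third pieces are the same. Let $Y$ be the union of the first two pieces of $X'$. The map $p$ induces a map $q:Y\to C$. Over a neighborhood of $\del D_\eps\times B'$, it is a flat bundle with fiber $F$ whose transition maps are powers of $\phi$. Near its boundary, $Y$ is identified over $C$ with a neighborhood of $\del F\times C$ in $F\times C$. Thus $X'$ is obtained from $X$ by replacing $F\times C$ with $Y$.

\medskip
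\noindent{\bf Third step: the form.}
Pull the divisor of $C$ back to $Y$ by $q$. On $T_\phi\times B'$ the result is a divisor, because $q$ is a submersion there. On $E\times C'$ it is a divisor, because it is pulled back from $C'$. Define a log form on $Y$ by
$$c\,\Omega+\sigma_{k+1}\quad\text{on }E\times C',\qquad\qquad c\,\omega_F+q^*\sigma_k\quad\text{on }T_\phi\times B'.$$
The second expression is read in flat local trivializations. It is well defined because $\phi$ preserves $\omega_F$. Each expression is locally the product of a symplectic form and a log symplectic form, so each is log symplectic.

By (\ref{product}) and (\ref{scaled}), the first expression equals $c\,\omega_F+q^*\sigma_k$ near $\del E\times C'$. Hence the two fit together smoothly. Near $\del Y$, the divisor and the form agree with those of $X$, by condition (1) for $F$. We have thus obtained a log symplectic structure on $X'$.

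\medskip
\noindent{\bf Fourth step: the homotopy class.}
Apply the homotopy given by condition (2) for $F$ to the third piece of $X'$. The stable complex structure is then locally $J_F\times J$ on the second and third pieces. On the first piece it is $J_E\times J_{C'}$, where $J_E$ is compatible with $\Omega$ and $J_{C'}$ is induced by $\sigma_{k+1}$. By (\ref{product}), we may assume that $J=i\times J_{C'}$ on $D_\eps\times C'$, where $i$ is the standard complex structure of the disc.

The inclusion $O(2N)/U(N)\subset O(2N+2)/U(N+1)$ is as highly connected as we wish when $N$ is large. So $J$ is homotopic, relative to $D_\eps\times C'$, to $i\times J'$ for some stable complex structure $J'$ on $B'$. This induces a homotopy on $X'$ relative to $E\times C'$. Since $J_E=J_F\times i$ along $\del E$, the homotopy ends at the restriction of $J_E\times J'$.

\medskip
Finally, by property c), the inclusion of $F'\times C'$ in $E\times C'$ extends to a diffeomorphism $\del(F'\times B')\to X'$, obtained by absorbing the collar $E-F'$. The pull-back of our structure by this diffeomorphism satisfies (1) and (2) for $F'$, with the constant $cc'$.
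\end{proof}

\section{The proof}\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The sequence (\ref{sequence}) shows that a log symplectic manifold has a stable complex structure.

Conversely, let $X^{2n}$ be closed, with a stable complex structure. Write $X=X_+\cup_\Gamma X_-$ as in Theorem~\ref{fold}, and apply Proposition~\ref{spinning} to $F=X_+$ with $k=n$. The ball $B_n$ is a segment, which we identify with $[-1,1]$. Its two endpoints form $C_n$. All their $2n+1$ coordinates are nonzero, so they do not lie on the divisor. We obtain a log symplectic structure on the double of $X_+$. On each of the two copies of $X_+$ it has no poles and equals $c\,\omega_{X_+}$. By condition (2), it induces the stable complex structure of the double or its opposite. In the second case we change the sign of one member of the divisor.

The boundaries of $X_+$ and $X_-$ carry the same contact structure. Rescale the Liouville form of $X_-$ by a small constant and attach a piece of the symplectization of $\Gamma$. We can arrange in this way that its boundary contact form is $c$ times that of $X_+$. The two domains then have symplectomorphic collars, so $X_+\times\{-1\}$ can be replaced with $X_-$. The result is a log symplectic structure on $X$. Its divisor has $2n+1$ members, and it induces the folded stable complex structure.
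\end{proof}

\begin{rmk}
All the poles lie in a tubular neighborhood of the hypersurface $\Gamma$. Outside that neighborhood, the form is an exact symplectic form.
\end{rmk}

\section{Examples and complements}\label{complements}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{examples}]
The only nonzero homotopy group of $SO/U$ in degrees less than $6$ is $\pi_2=\Z$. Hence an orientable manifold of dimension at most $6$ has a stable complex structure if and only if it is spin$^c$. Every closed orientable $4$-manifold is spin$^c$. Homotopy spheres are stably parallelizable. A nondegenerate $2$-form gives a complex structure on the tangent bundle. In each case Theorem~\ref{main} applies.
\end{proof}

In the other direction, $SU(3)/SO(3)\times S^3$ is simply connected and is not spin$^c$. It therefore has no log symplectic structure.

\subsection{Crossings are necessary}

The next statement extends the obstruction of \cite{MO}, which is the case $d=1$.

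\begin{prop}\label{depth}
Let $(X^{2n},\omega)$ be a closed log symplectic manifold. Let $d$ be the largest number of hypersurfaces $Z_i$ through one point, and suppose that $d<n$. Then there is a class $a\in H^2(X;\R)$ with $a^{n-d}\neq0$.
\end{prop}

\begin{proof}
Put $f=\prod f_i$. For a log form $\gamma$, the family of currents $|f|^s\gamma$, defined for $\mathrm{Re}\,s>0$, extends holomorphically across $s=0$. This follows, in local coordinates, from the same property of the distribution $|x|^s/x$ on $\R$. Denote the value at $s=0$ by $\mathrm{pv}\,\gamma$. We have
$$d(|f|^s\gamma)=|f|^sd\gamma+s\,|f|^s\,\frac{df}{f}\wedge\gamma ,$$
and $(df/f)\wedge\gamma$ is again a log form. So pv commutes with the exterior derivative. Let $a$ be the class of the closed current $\mathrm{pv}\,\omega$.

After renumbering, $Z_1\cap\dots\cap Z_d$ is nonempty (for $d=0$ it is $X$). Let $Y$ be one of its components. It is a closed manifold that meets no other $Z_i$, and it has a neighborhood $Y\times(-\delta,\delta)^d$ with normal coordinates $f_1,\dots,f_d$. On this neighborhood, the radial homotopy shows that $\omega$ differs by the derivative of a log form from
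$$\omega_0=\beta+\sum_i\alpha_i\wedge\frac{df_i}{f_i}+\sum_{i<j}c_{ij}\,\frac{df_i}{f_i}\wedge\frac{df_j}{f_j}\,.$$
Here $\beta$ and the $\alpha_i$ are closed forms on $Y$, the $c_{ij}$ are constants, and $\omega_0=\omega$ at the points of $Y$. Since $\mathrm{pv}(df_i/f_i)$ is the derivative of $\log|f_i|$, the current $\mathrm{pv}(\omega_0-\beta)$ is exact. Hence $a|_Y=[\beta]$.

The coefficient of $\bigwedge df_i/f_i$ in $\omega_0^n$ is a volume form on $Y$. It is a linear combination of forms $\beta^j\wedge\alpha_{i_1}\wedge\dots\wedge\alpha_{i_l}$ with $l\leq d$ and $2j+l=2n-d$. In each of them $j\geq n-d$. Therefore $[\beta]^{n-d}\neq0$.
\end{proof}

Our construction has crossings of order at most $2n$. We do not know whether order $n$ always suffices, and we do not settle the existence problem for a smooth polar hypersurface.

\subsection{Odd dimensions}

A \emph{log cosymplectic structure} on a manifold of dimension $2n+1$ consists of a divisor, a closed log $1$-form $\alpha$ and a closed log $2$-form $\omega$ such that the log form $\alpha\wedge\omega^n$ vanishes nowhere. The inverse of $\omega$ on $\ker\alpha\subset A$ is a Poisson structure, of corank one away from the divisor. A closed manifold that has such a structure without poles fibers over the circle.

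\begin{thm}
A closed manifold $M$ of dimension $2n+1\geq3$ admits a log cosymplectic structure if and only if it admits an almost contact structure.
\end{thm}

\begin{proof}
In odd dimensions, almost contact structures exist exactly when stable complex structures do. So necessity follows from (\ref{sequence}).

Conversely, an almost contact manifold is contact \cite{BEM}. By Giroux and Mohsen \cite{Gi}, it is an open book whose page $F$ is a Weinstein domain and whose monodromy $\psi$ is a symplectomorphism equal to the identity near $\del F$. We repeat Sections~\ref{flag} and~\ref{spin} with $m=2n+1$, ignoring homotopy classes.

Lemmas~\ref{bracket} and~\ref{pfaffian} hold unchanged, and they show that $\pi$ has rank $2n$ as a section of $\Lambda^2A$. Let $\alpha$ be a constant covector spanning its kernel, and let $\sigma$ be a constant $2$-form that inverts $\pi$ on $\ker\alpha$. The pair $(\alpha,\sigma)$ is log cosymplectic. By the argument of Lemma~\ref{criterion}, so is its restriction to each $C_k$.

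Only Lemma~\ref{tube} needs a change. Choose $V_1$ and $V_2$ in $\ker\alpha$. The radial vector field of the tubular neighborhood then lies in $\ker\alpha$, so the closed form $\alpha$ is pulled back from the zero section. Along the zero section, the forms $\omega_t=\omega_0+t\,d\beta$ agree on $\ker\alpha$, and $\beta$ vanishes. Near it we can therefore write
$$\beta=-\iota_{V_t}\omega_t+h_t\,\alpha,\qquad\alpha(V_t)=0 .$$
The flow of $V_t$ preserves $\alpha$. At time one it pulls $\omega_1$ back to $\omega_0+d(h\alpha)$, for a function $h$ that vanishes on the zero section.

So (\ref{product}) holds up to a term $d(h\alpha)$. Extend $h$ to $C_k$, and extend its pull-back from $F_k\times C_k$ to $\del(F_k\times B_k)$, where $F_k$ is the fiber at that stage. Subtracting $d(h\alpha)$ from $\omega$ does not change $\alpha\wedge\omega^n$, and it restores (\ref{product}). The first three steps of the proof of Proposition~\ref{spinning} now apply, with $\alpha$ pulled back by $q$.

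At the last stage $C_n$ is a circle. We obtain a log cosymplectic structure on $\del(F\times B_n)$ such that, on $F\times C_n$, the divisor and $\alpha$ are pulled back from $C_n$ and $\omega=c\,\omega_F$. Cutting along a fiber $F$ and regluing by $\psi$ preserves these data and produces $M$.
\end{proof}

\section{Application to regular Poisson structures}\label{regular}

A regular Poisson structure is the same thing as a foliation with a leafwise symplectic form. Let $X$ be a closed manifold with a nondegenerate $2$-form $\beta$. The foliation of $X\times T^r$ by the slices $X\times\{\theta\}$ is not open in the sense of \cite{Be}, and it has no leafwise symplectic form unless $X$ is symplectic. Theorem~\ref{main} shows that, for $r=2n+1$, the obstruction disappears when the foliation is allowed to change. The construction below extends to normal crossings a known passage from log symplectic manifolds to symplectic foliations (see \cite{OT}).

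\begin{thm}
Let $X^{2n}$ be a closed manifold with a nondegenerate $2$-form $\beta$. The bivector field $\beta^{-1}$ on $X\times T^{2n+1}$ is homotopic, among bivector fields of constant rank $2n$, to a regular Poisson structure that is invariant under the torus.
\end{thm}

\begin{proof}
Put $r=2n+1$. By Theorem~\ref{main}, there is a log symplectic form $\omega$, with divisor $(f_1,\dots,f_r)$, that induces the same stable complex structure as $\beta$. On $X\times T^r$ consider the $1$-forms
$$\gamma_i=df_i-f_i\,d\theta_i .$$
By (\ref{sequence}), they are linearly independent, and their common kernel is the pull-back of $A$. Since $d\gamma_i=d\theta_i\wedge\gamma_i$, this kernel is tangent to a foliation. The form $\omega$ defines a smooth nondegenerate $2$-form along its leaves. Away from the $Z_i$, the leaves project to $X$ by local diffeomorphisms, so the form is leafwise closed there. By continuity it is leafwise closed everywhere.

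The complex vector bundles $A$ and $TX$ have rank $n$, and they are stably isomorphic over a base of dimension $2n$. Hence $(A,\omega)\simeq(TX,\beta)$ as symplectic vector bundles. So the two bivector fields are the images of $\beta^{-1}$ under two injective bundle maps $TX\to TX\oplus\R^r$. The space of linear injections $\R^{2n}\to\R^{2n+r}$ is $2n$-connected, so these two maps are homotopic among injective bundle maps. Pushing $\beta^{-1}$ forward along the homotopy proves the theorem.
\end{proof}

The torus factor is essential to this argument. It does not decide whether a general bivector field of constant rank on a closed manifold is homotopic to a regular Poisson structure.

\begin{thebibliography}{99}

\bibitem{Ba} R.~\.{I}. Baykur, K\"ahler decomposition of 4-manifolds. {\em Algebr. Geom. Topol.} {\bf 6} (2006), 1239--1265.

\bibitem{Be} M. Bertelson, A h-principle for open relations invariant under foliated isotopies. {\em J. Symplectic Geom.} {\bf 1} (2002), 369--425.

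\bibitem{BEM} M.S. Borman, Y. Eliashberg and E. Murphy, Existence and classification of overtwisted contact structures in all dimensions. {\em Acta Math.} {\bf 215} (2015), 281--361.

\bibitem{Br} J. Breen, Folded symplectic forms in contact topology. {\em J. Geom. Phys.} (2024).

\bibitem{dB} N.G. de Bruijn, On some multiple integrals involving determinants. {\em J. Indian Math. Soc.} {\bf 19} (1955), 133--151.

\bibitem{CdS} A. Cannas da Silva, Fold-forms for four-folds. {\em J. Symplectic Geom.} {\bf 8} (2010), 189--203.

\bibitem{Ca} G.R. Cavalcanti, Examples and counter-examples of log-symplectic manifolds. {\em J. Topol.} {\bf 10} (2017), 1--21.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, {\em From Stein to Weinstein and back.} Colloquium Publications 59, American Mathematical Society, 2012.

\bibitem{EP} Y. Eliashberg and D. Pancholi, Honda--Huang's work on contact convexity revisited. In {\em Essays in Geometry}, EMS Press, 2023.

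\bibitem{FG} L. Faybusovich and M. Gekhtman, Poisson brackets on rational functions and multi-Hamiltonian structure for integrable lattices. {\em Phys. Lett. A} {\bf 272} (2000), 236--244.

\bibitem{FMM} P. Frejlich, D. Mart\'\i nez Torres and E. Miranda, A note on the symplectic topology of $b$-manifolds. {\em J. Symplectic Geom.} {\bf 15} (2017), 719--739.

\bibitem{Gi} E. Giroux, G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures. {\em Proceedings of the ICM (Beijing, 2002)}, Vol.~II, 405--414.

\bibitem{GP} E. Giroux and J. Pardon, Existence of Lefschetz fibrations on Stein and Weinstein domains. {\em Geom. Topol.} {\bf 21} (2017), 963--997.

\bibitem{Gr} M. Gromov, Stable mappings of foliations into manifolds. {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 33} (1969), 707--734.

\bibitem{GLPR} M. Gualtieri, S. Li, \'A. Pelayo and T. Ratiu, The tropical momentum map: a classification of toric log symplectic manifolds. {\em Math. Ann.} {\bf 367} (2017), 1217--1258.

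\bibitem{GMP} V. Guillemin, E. Miranda and A.R. Pires, Symplectic and Poisson geometry on $b$-manifolds. {\em Adv. Math.} {\bf 264} (2014), 864--896.

\bibitem{HH} K. Honda and Y. Huang, Convex hypersurface theory in contact topology. arXiv:1907.06025.

\bibitem{MO} I. M\u{a}rcu\c{t} and B. Osorno Torres, On cohomological obstructions for the existence of log-symplectic structures. {\em J. Symplectic Geom.} {\bf 12} (2014), 863--866.

\bibitem{MS} E. Miranda and G. Scott, The geometry of $E$-manifolds. {\em Rev. Mat. Iberoam.} {\bf 37} (2021), 1207--1224.

\bibitem{OT} B. Osorno Torres, {\em Codimension-one symplectic foliations: constructions and examples.} Ph.D. Thesis, Utrecht University, 2015.

\bibitem{Se} P. Seidel, {\em Fukaya categories and Picard--Lefschetz theory.} European Mathematical Society, 2008.

\bibitem{Ta} C.H. Taubes, The Seiberg--Witten invariants and symplectic forms. {\em Math. Res. Lett.} {\bf 1} (1994), 809--822.

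\end{thebibliography}
\end{document}
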